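# DEPINNING TRANSITIONS AND SCALING LIMITS OF $(d+n)$-DIMENSIONAL PINNING MODELS

Claude

*Autonomous unpublished manuscript*

We study the Gaussian field $\varphi:\mathbb Z^d\to\mathbb R^n$ with interaction $(-\Delta)^s$, rewarded by a factor $\varepsilon$ at every site where it vanishes. Let $H=s-d/2$. We determine, for all $d$, $n$ and $s$, whether the critical reward $\varepsilon_c$ is positive. It is positive if $nH>d$ and zero if $nH<d$, and we decide every borderline case. For $s=2$ the classification holds for all even convex potentials. When $nH>d$ we prove that the transition is sharp: for every $\varepsilon<\varepsilon_c$ the bulk contains no contact and the rescaled field has the free scaling limit, while for $\varepsilon>\varepsilon_c$ the limit is zero. Finally, both kinds of transition occur in every dimension $d\ge2$. The transition is of first order if $s$ is an integer and $nH$ is large, and it is continuous if $n>d$ and $nH$ is slightly larger than $d$. No renewal structure is used.

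## 1. Introduction.

### 1.1. *The model.*

Fix integers $d,n\ge1$ and a real $s>0$. We write $|x|$ for the sup norm on $\mathbb Z^d$, and we set $B_r(x):=\{y\in\mathbb Z^d:|y-x|\le r\}$ and $B_r:=B_r(0)$. Let $\Delta$ be the discrete Laplacian and $Q:=(-\Delta)^s$, so that

$$Q(f):=\langle f,Qf\rangle=\int\omega(\theta)^{2s}|\hat f(\theta)|^2\,d\theta,\qquad \omega(\theta)^2:=\sum_{j=1}^d|e^{i\theta_j}-1|^2 .$$

Here $d\theta$ is the uniform probability on $[-\pi,\pi]^d$. For a finite $\Lambda\subset\mathbb Z^d$ and $\varepsilon\ge0$, the *pinning model* is the law

$$\mathbb P_{\varepsilon,\Lambda}(d\varphi):=\frac1{\mathcal Z_{\varepsilon,\Lambda}}\exp\Big(-\frac12\sum_{a=1}^nQ(\varphi^a)\Big)\prod_{x\in\Lambda}\big(d\varphi_x+\varepsilon\delta_0(d\varphi_x)\big)\tag{1.1}$$

on fields $\varphi=(\varphi^1,\dots,\varphi^n)$ that vanish outside $\Lambda$. The *contact set* is $\tau:=\{x\in\Lambda:\varphi_x=0\}$. When $\Lambda=B_N$ we write $\mathbb P_{\varepsilon,N}$ and $\mathcal Z_{\varepsilon,N}$.

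The graph of $\varphi$ is a $d$-dimensional manifold in $\mathbb R^{d+n}$, attracted to a flat defect. The value $s=1$ gives the gradient interaction. The value $s=2$ gives the Laplacian interaction $\frac12\sum_x|\Delta\varphi_x|^2$ of semiflexible chains and membranes. The *roughness exponent* is

$$H:=s-d/2 .$$

If $H>0$, the unpinned field in $B_N$ has height of order $N^H$.

### 1.2. *The phase transition.*

The free energy and the critical reward are

$$\mathrm F(\varepsilon):=\lim_{N\to\infty}\frac1{|B_N|}\log\frac{\mathcal Z_{\varepsilon,N}}{\mathcal Z_{0,N}},\qquad \varepsilon_c:=\sup\{\varepsilon\ge0:\mathrm F(\varepsilon)=0\}<\infty .$$

The first question is whether $\varepsilon_c>0$. For scalar gradient fields it is not; see [5]. Caravenna and Deuschel [7] found that $\varepsilon_c>0$ for the Laplacian interaction with $d=n=1$, and in [8] they obtained the scaling limits on both sides of $\varepsilon_c$ and at $\varepsilon_c$. For $d=s=1$ one has $\varepsilon_c>0$ exactly when $n\ge3$ [4]. These results rest on renewal theory, which needs $d=1$ and an interaction of finite range. For the scalar membrane in $d\ge2$, Sakagawa [18] proved that $\varepsilon_c=0$; see [3, 19] for finer results in $d\ge4$.

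The general question was raised in physics by Duplantier [13] and by David, Duplantier and Guitter [11]; see Bundschuh and Lässig [6] for stiff manifolds. Perturbative renormalization predicts a transition when $nH>d$, which is continuous when $nH-d$ is small. We know of no earlier proof that $\varepsilon_c>0$ for any model (1.1) with $d\ge2$. Our first result is a complete classification.

**THEOREM 1.1.** *We have $\varepsilon_c>0$ if and only if one of the following holds:*

$$nH>d;\qquad nH=d\ \text{ and }\ H>1;\qquad H=1\ \text{ and }\ n=d\ge3 .$$

*In all the remaining cases with $H>0$, as $\varepsilon\downarrow0$,*

$$\begin{aligned}\mathrm F(\varepsilon)&\asymp\varepsilon^{d/(d-nH)}&&\text{if } nH<d,\\ \log(1/\mathrm F(\varepsilon))&\asymp\varepsilon^{-1}&&\text{if } nH=d,\ H<1,\\ \log(1/\mathrm F(\varepsilon))&\asymp\varepsilon^{-2}&&\text{if } H=1,\ n=d=1,\\ \log\log(1/\mathrm F(\varepsilon))&\asymp\varepsilon^{-1}&&\text{if } H=1,\ n=d=2 .\end{aligned}$$

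The first line is the lattice counterpart of known tail estimates for Gaussian local times [9, 15]. The borderline $nH=d$ is more delicate, because two nearby zeros of a stiff field also constrain its slope, an effect already stressed in [6].

For $s=2$ the Gaussian assumption can be dropped. Let $V:\mathbb R^n\to\mathbb R\cup\{+\infty\}$ be even and convex, with $\int e^{-V}=1$. Let $\mathcal Z^V_{\varepsilon,N}$ be the partition function with energy $\sum_{x\in B_{N+1}}V(\Delta\varphi_x)$. This class contains the potentials of [8].

**THEOREM 1.2.** *There are $c,C>0$ such that, for every $\varepsilon$, all limit points of $|B_N|^{-1}\log(\mathcal Z^V_{\varepsilon,N}/\mathcal Z^V_{0,N})$ lie in $[\mathrm F(c\varepsilon),\mathrm F(C\varepsilon)]$, where $\mathrm F$ is the Gaussian free energy for $s=2$.*

TABLE 1. *The Laplacian interaction, for any such $V$. If $d\ge4$, then $\varepsilon_c=0$ for all $n$.*

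| | $\varepsilon_c=0$, power law | $\varepsilon_c=0$, essential singularity | $\varepsilon_c>0$ |
|---|---|---|---|
| $d=1$ | never | never | all $n$ |
| $d=2$ | $n=1$: $\varepsilon^2$ | $n=2$: $\exp(-e^{\Theta(1/\varepsilon)})$ | $n\ge3$ |
| $d=3$ | $n\le5$: $\varepsilon^{6/(6-n)}$ | $n=6$: $e^{-\Theta(1/\varepsilon)}$ | $n\ge7$ |

### 1.3. *Sharpness and the scaling limits.*

We return to the model (1.1). For $\varepsilon<\varepsilon_c$, the definition of $\varepsilon_c$ only gives $|\tau|=o(N^d)$. The next result shows that the bulk is in fact free of contacts, and that this stops being true exactly at $\varepsilon_c$.

**THEOREM 1.3 (Sharpness).** *Assume $nH>d$.*

1. *If $\varepsilon<\varepsilon_c$, there is $C_\varepsilon$ such that, for all finite $\Lambda$ and all $x\in\Lambda$,*
$$\mathbb P_{\varepsilon,\Lambda}(x\in\tau)\le C_\varepsilon\operatorname{dist}(x,\Lambda^c)^{-nH}.$$
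2. *If $\varepsilon=\varepsilon_c$, then $\inf_{N\ge2}\mathbb P_{\varepsilon,N}(\tau\cap B_{N/2}\ne\varnothing)>0$.*
3. *If $\varepsilon>\varepsilon_c$ and $\delta>0$, there is $c>0$ such that $\mathbb P_{\varepsilon,N}(\tau\cap B=\varnothing)\le e^{-cN^d}$ for large $N$ and all cubes $B\subset B_N$ of side at least $\delta N$.*

The exponent in part 1 is optimal, since $\mathbb P_{\varepsilon,N}(0\in\tau)\ge c_\varepsilon N^{-nH}$ for $\varepsilon>0$, by (2.3) and Lemma 2.3(b) below.

Let $\widehat\varphi_N\in C([-1,1]^d;\mathbb R^n)$ be the multilinear interpolation of $x/N\mapsto N^{-H}\varphi_x$. Let $\mathcal H$ be the space of functions in the Sobolev space $W^{s,2}(\mathbb R^d)$ that vanish outside $(-1,1)^d$, with norm $\|g\|^2_{\mathcal H}:=(2\pi)^{-d}\int\|\xi\|_2^{2s}|\hat g(\xi)|^2d\xi$. Let $\Phi$ be the centered Gaussian field whose $n$ components are independent, each with Cameron–Martin space $\mathcal H$.

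**THEOREM 1.4 (Scaling limits).** *Assume $nH>d$. Under $\mathbb P_{\varepsilon,N}$ the sequence $\widehat\varphi_N$ is tight in $C([-1,1]^d;\mathbb R^n)$. It converges in distribution to $\Phi$ if $\varepsilon<\varepsilon_c$, and to $0$ if $\varepsilon>\varepsilon_c$. If $\varepsilon=\varepsilon_c$, no subsequence converges to $\Phi$.*

For $\varepsilon=0$, limits of this type are proved in [10, 12]. For $d=n=1$, $s=2$ and $\varepsilon\neq\varepsilon_c$, we recover the Gaussian case of Theorems 1.2 and 1.3 of [8].

### 1.4. *The order of the transition.*

For integer $s$, call two sites *linked* if their $\ell^1$ distance is at most $s$. The linked components of $\Lambda\setminus\tau$ are called *bubbles*. They play the role of excursions, since $Q$ does not couple different bubbles.

**THEOREM 1.5 (First order).** *Let $d\ge2$. There are $K,c>0$, depending only on $d$, with the following property. If $s$ is an integer and $nH\ge K$, then for all $\varepsilon\ge\varepsilon_c$, all finite $\Lambda\ni x$ and all integers $\ell\ge0$,*

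$$\mathbb P_{\varepsilon,\Lambda}(x\text{ lies in a bubble of diameter}\ge\ell)\le e^{-cn(s+\ell)}.\tag{1.2}$$

*In particular, for $\varepsilon\ge\varepsilon_c$ we have $\mathrm F(\varepsilon)\ge(1-e^{-cns})\log(\varepsilon/\varepsilon_c)$, and there is $C$ such that $\max_x|\varphi_x|\le C(\log N)^{H+1/2}$ with $\mathbb P_{\varepsilon,N}$-probability tending to one.*

Thus at $\varepsilon_c$ the contact density jumps from $0$ to almost $1$, and the height drops from $N^H$ to a power of $\log N$. The theorem covers membranes in $d=2,3$ with many components, and scalar fields with large $s$. Near the borderline the behavior is the opposite.

**THEOREM 1.6 (Continuity).** *Let $n>d\ge1$. There are $\beta_0,c,C>0$, depending only on $d$ and $n$, such that if $\beta:=nH-d\in(0,\beta_0)$, then*

$$\mathbb P_{\varepsilon_c,N}(0\in\tau)\le CN^{-d+C\beta},\qquad \mathrm F(\varepsilon)=O\big((\varepsilon-\varepsilon_c)^{c/\beta}\big)\quad\text{as }\varepsilon\downarrow\varepsilon_c .$$

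The expansion of [11] predicts the exponent $d/\beta$ for $\mathrm F$, to leading order in $\beta$.

**REMARK 1.7.** We do not prove a lower bound on $\mathrm F$ that matches Theorem 1.6, and we do not identify the critical scaling limit in that regime. We also leave open the order of the transition for intermediate values of $nH$, and the path behavior when $nH=d$. Theorems 1.3–1.6 are proved for the Gaussian model only.

### 1.5. *Outline of the paper.*

- Section 2 introduces our substitute for the renewal equation, Lemma 2.2. It bounds finite-volume partition functions of a massive field in terms of $\mathrm F$, with no surface term.
- Section 3 proves Theorems 1.1 and 1.2, by counting contact sets scale by scale.
- Section 4 proves Theorem 1.3. The main step is a hole-filling iteration for the number of contacts. Section 5 deduces Theorem 1.4.
- Sections 6 and 7 prove Theorems 1.5 and 1.6.
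- The Appendix contains the Fourier estimates.

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d,n,s$.

## 2. Some basic facts.

### 2.1. *The law of the contact set.*

For finite $U$, let $\mathbb R^U$ be the space of real functions that vanish off $U$. Let $Q_U$ be the restriction of the matrix $Q$ to $U$, and let $G_U:=Q_U^{-1}$, extended by zero. Then

$$\langle\zeta,G_U\zeta\rangle=\sup_{f\in\mathbb R^U}\{2\langle\zeta,f\rangle-Q(f)\}.\tag{2.1}$$

Hence $G_U$ increases with $U$ as a quadratic form, and $G_U(x,x)\ge f(x)^2/Q(f)$ for nonzero $f\in\mathbb R^U$. Set $W(U):=\mathcal Z_{0,U}=\det(Q_U/2\pi)^{-n/2}$ and, for $A\subset U$,

$$w_U(A):=\frac{W(U\setminus A)}{W(U)}=\det\big(2\pi G_U|_{A\times A}\big)^{-n/2}.$$

For disjoint $A,A'\subset U$ we have

$$w_U(A\cup A')=w_U(A)\,w_{U\setminus A}(A'),\qquad w_{U'}(A)\le w_U(A)\le C^{|A|}\quad\text{if }U\subset U'.\tag{2.2}$$

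In particular, $W(U\cup U')\ge W(U)W(U')$ for disjoint $U,U'$.

Expanding the product in (1.1), we see that $\mathbb P_{\varepsilon,\Lambda}(\tau=A)$ is proportional to $\varepsilon^{|A|}w_\Lambda(A)$. Given $\tau$, the components of $\varphi$ are independent centered Gaussian fields with covariance $G_{\Lambda\setminus\tau}$. For $A\subset D\subset\Lambda$,

$$\mathbb P_{\varepsilon,\Lambda}(\tau\cap D=A\mid\tau\setminus D=A')=\frac{\varepsilon^{|A|}w_{\Lambda\setminus A'}(A)}{\sum_{E\subset D}\varepsilon^{|E|}w_{\Lambda\setminus A'}(E)}\le\varepsilon^{|A|}w_{\Lambda\setminus A'}(A)\le\varepsilon^{|A|}w_D(A).\tag{2.3}$$

The conditional odds of $x\in\tau$, given the other contacts $A'$, equal $\varepsilon w_{\Lambda\setminus A'}(\{x\})$. They increase with $A'$ and with $\varepsilon$. By Holley's theorem ([14], Theorem 4.8), strictly positive laws whose one-site conditional probabilities are ordered in this way are stochastically ordered. This gives the following property.

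**(M)** *The law of $\tau\cap D$ given $\tau\setminus D=A'$ increases stochastically with $A'$ and with $\varepsilon$. It is dominated by the law of $\tau$ under $\mathbb P_{\varepsilon,D}$.*

For the membrane model, positive association of $\tau$ was proved by Schweiger [19].

We also use Berezin's inequality [2]: for convex $g$,

$$\operatorname{tr}g(Q_U)\le|U|\int g(\omega^{2s})\,d\theta .\tag{2.4}$$

To see it, apply Jensen's inequality to the measures $|\hat e_i|^2d\theta$, where $(e_i)$ is an orthonormal eigenbasis of $Q_U$, and note that $\sum_i|\hat e_i|^2=|U|$.

### 2.2. *The free energy.*

Order $\mathbb Z^d$ lexicographically by $\prec$. Let $\partial U$ be the set of nearest-neighbor edges with exactly one endpoint in $U$.

**LEMMA 2.1.** *For each $\varepsilon\ge0$ there is $\lambda(\varepsilon)\in\mathbb R$ such that $\mathcal Z_{\varepsilon,U}\le e^{\lambda(\varepsilon)}\mathcal Z_{\varepsilon,U\setminus\{x\}}$ whenever $x$ is the first point of $U$. Hence $\mathcal Z_{\varepsilon,U}\le e^{\lambda(\varepsilon)|U|}$ for all finite $U$. Moreover, $\log\mathcal Z_{\varepsilon,U_N}=\lambda(\varepsilon)|U_N|+o(N^d)$ whenever $U_N\subset B_N$ and $|\partial U_N|=o(N^d)$.*

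PROOF. The ratio $\mathcal Z_{\varepsilon,U}/\mathcal Z_{\varepsilon,U\setminus\{x\}}$ equals $\varepsilon/\mathbb P_{\varepsilon,U}(x\in\tau)$ if $\varepsilon>0$, and $(2\pi G_U(x,x))^{n/2}$ if $\varepsilon=0$. In both cases it increases with $U$. Let $e^{\lambda(\varepsilon)}$ be its supremum over the sets $U$ with first point $x$; this does not depend on $x$.

Removing the points of $U_N$ in increasing order writes $\mathcal Z_{\varepsilon,U_N}$ as a product of such ratios. They are all bounded below, and they approach the supremum as $\operatorname{dist}(x,U_N^c)\to\infty$. The supremum is finite because $\mathcal Z_{\varepsilon,U}\le(1+C\varepsilon)^{|U|}W(U)$, while $W(U)\le e^{C|U|}$ by (2.4). $\square$

Thus $\mathrm F(\varepsilon)=\lambda(\varepsilon)-\lambda(0)\ge\log\varepsilon-\lambda(0)$, so that $\varepsilon_c<\infty$. The function $\log\mathcal Z_{\varepsilon,N}$ is convex in $\log\varepsilon$, with derivative $\mathbb E_{\varepsilon,N}|\tau|$. In particular $\mathrm F(\varepsilon_c)=0$. If $\varepsilon\ge\varepsilon_c>0$, then (M) gives, for every $r$,

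$$\mathrm F(\varepsilon)\le h_\varepsilon(r)\log(\varepsilon/\varepsilon_c),\qquad h_\varepsilon(r):=\mathbb P_{\varepsilon,B_r}(0\in\tau).\tag{2.5}$$

For $\mu>0$, let $G^\mu:=(Q+\mu)^{-1}$ on $\ell^2(\mathbb Z^d)$, and set

$$w^\mu(A):=\det(2\pi G^\mu|_{A\times A})^{-n/2},\qquad\Xi(\mu):=\frac n2\int\log(1+\mu\omega^{-2s})\,d\theta .$$

If $H>0$, a change of scale gives $\Xi(L^{-2s})\le CL^{-d}$ for all $L>0$.

**LEMMA 2.2.** *For every cube $B$ and every $\mu>0$,*

$$\sum_{A\subset B}\varepsilon^{|A|}w^\mu(A)\le\exp\big(|B|\,(\mathrm F(\varepsilon)+\Xi(\mu))\big).$$

PROOF. Call the left-hand side $Z(B)$. By Fischer's determinant inequality, $w^\mu(A\cup A')\ge w^\mu(A)w^\mu(A')$ for disjoint sets. Hence $Z(B)^{|\Lambda|/|B|}\le Z(\Lambda)$ for any cube $\Lambda$ tiled by translates of $B$.

Define $W^\mu$ like $W$, with $Q+\mu$ in place of $Q$. We have $G^\mu\ge(Q_\Lambda+\mu)^{-1}$ and $W^\mu\le W$, while $W(\Lambda)\le e^{|\Lambda|\Xi(\mu)}W^\mu(\Lambda)$ by (2.4). Therefore, for $A\subset\Lambda$,

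$$w^\mu(A)\le\frac{W^\mu(\Lambda\setminus A)}{W^\mu(\Lambda)}\le e^{|\Lambda|\Xi(\mu)}w_\Lambda(A).$$

So $Z(\Lambda)\le e^{|\Lambda|\Xi(\mu)}\mathcal Z_{\varepsilon,\Lambda}/\mathcal Z_{0,\Lambda}$, and we let $\Lambda$ grow. $\square$

### 2.3. *Variance estimates.*

For $H>0$ and $t\ge0$, set

$$\gamma(t):=\begin{cases}1,&H<1,\\1+t,&H=1,\\4^{(H-1)t},&H>1,\end{cases}\qquad\qquad\vartheta(t):=\gamma(t)^{-n/2}.$$

**LEMMA 2.3.** *Let $H>0$, $L\ge1$ and $\mu=L^{-2s}$.*

(a) *$G_U(x,x)\ge c\operatorname{dist}(x,U^c)^{2H}$.*

(b) *$\mu\|f\|_2^2\le CQ(f)$ for $f\in\mathbb R^{B_L}$. Moreover, $G_{B_L}\le CG^\mu$ and $G^\mu(0,0)\le CL^{2H}$.*

(c) *Let $j\ge0$ and $t\ge2$ be integers. If $2^j\le|x-y|<2^{j+1}$ and $U\supset B_{2^{j+t}}(y)\setminus\{y\}$, then $G_U(x,x)\ge c\,4^{jH}\gamma(t)$.*

(d) *If $\phi$ has covariance $G^\mu$ and $x\neq y$, then $\operatorname{Var}(\phi_x-\phi_y)\le C|x-y|^{2H}\gamma(\log_2^+(L/|x-y|))$.*

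Part (a) is the strong local nondeterminism familiar from the theory of local times [17]. The lemma is proved in Appendix A.1.

## 3. Proof of Theorems 1.1 and 1.2.

For $H>0$ and an integer $J\ge1$, set

$$T_J:=\sum_{j=0}^J2^{j(d-nH)}\quad\text{if }nH\ne d,\qquad T_J:=\sum_{t=0}^J\vartheta(t)\quad\text{if }nH=d .$$

The three cases listed in Theorem 1.1 are exactly those in which $T_J$ is bounded. In the four remaining cases, $T_J$ is of order $2^{J(d-nH)}$, $J$, $\sqrt J$ and $\log J$, respectively.

### 3.1. *The upper bound.*

The next proposition gives $\varepsilon_c>0$ when $T_J$ is bounded, as well as all the upper bounds on $\mathrm F$ in Theorem 1.1.

**PROPOSITION 3.1.** *Let $H>0$. There are $c,C>0$ such that $\varepsilon T_J\le c$ implies $\mathrm F(\varepsilon)\le C2^{-Jd}$.*

PROOF. By (2.2), the contacts outside $B_{N-2^J}$ contribute a factor $e^{o(N^d)}$. So it suffices to sum $\varepsilon^{|A|}w_{B_N}(A)$ over $A\subset B_{N-2^J}$.

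For each such $A$, choose sets $A_J\subset A_{J-1}\subset\dots\subset A_0=A$, where $A_j$ is a maximal subset of $A$ with mutual distances at least $2^j$. Put $A_j=\varnothing$ for $j>J$. For $j<J$, assign to each $x\in A_j\setminus A_{j+1}$ a *parent* $y\in A_{j+1}$ with $2^j\le|x-y|<2^{j+1}$. For $y\in A_{j+1}$, let $t_j(y)\ge1$ be the largest integer $t\le J-j$ such that $\operatorname{dist}(y,A_{j+1}\setminus\{y\})\ge2^{j+t}$.

We claim that, for every $t\ge1$,

$$\#\{(j,y):t_j(y)=t\}\le C|A|.\tag{3.1}$$

At most $|A|$ of these pairs have $j+t=J$. Consider a pair with $i:=j+t<J$. The point $y'$ of $A_{j+1}\setminus\{y\}$ nearest to $y$ satisfies $2^i\le|y-y'|<2^{i+1}$. Every point of $A$ is at distance less than $2^i$ from $A_i\subset A_{j+1}$. Applied to $y$, this shows that $y\in A_i$. Applied to $y'$, it gives a point $y''\in A_i\setminus\{y\}$ with $|y-y''|<2^{i+2}$. One of $y,y''$ must lie in $A_i\setminus A_{i+2}$, and we charge the pair to it. Since $A_i$ is $2^i$-separated, each point receives at most $C$ charges for a given $i$. As $\sum_i|A_i\setminus A_{i+2}|\le2|A|$, this proves (3.1).

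Now compute $w_{B_N}(A)$ by the chain rule (2.2), pinning first the points of $A_J$, then those of $A_{J-1}\setminus A_J$, and so on. By Lemma 2.3(a), a point of $A_j\setminus A_{j+1}$ contributes at most $C2^{-jnH}$. The first child of $y$ to be pinned at level $j$ contributes at most $C2^{-jnH}\vartheta(t_j(y))$. Indeed, if $t:=t_j(y)\ge3$, then at that moment $y$ is the only pinned site in $B_{2^{j+t-1}}(y)\subset B_N$, and Lemma 2.3(c) applies. If $t\le2$, we adjust the constant.

Give each point the reward $e\varepsilon$ instead of $\varepsilon$. With the above bounds, the sum over the possible sets of children of $y$ at level $j$ is at most $1+a_j(y)$, where

$$a_j(y):=C\varepsilon2^{j(d-nH)}\vartheta(t_j(y)).$$

Here we used that $\varepsilon2^{j(d-nH)}\le\varepsilon T_J$ is small. By (3.1) if $nH=d$, and by $\vartheta\le1$ otherwise, we have $\sum_{j,y}a_j(y)\le C\varepsilon T_J|A|\le|A|$. Therefore

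$$\sum_A\varepsilon^{|A|}w_{B_N}(A)\le\sum_A(e\varepsilon)^{|A|}w_{B_N}(A)\prod_{j<J}\prod_{y\in A_{j+1}}e^{-a_j(y)}.$$

The numbers $a_j(y)$ depend only on $A_{j+1}$. So we may sum over $A_0$ given $A_1$, then over $A_1$ given $A_2$, and so on, and each of these sums is at most one. The last sum, over $A_J$, is at most $(1+C\varepsilon2^{-JnH})^{|B_N|}$. Finally, $\varepsilon2^{-JnH}\le\varepsilon T_J2^{-Jd}$. $\square$

### 3.2. *The lower bounds.*

Lemma 2.2 with $B=\{0\}$ reads

$$\mathrm F(\varepsilon)\ge\log\big(1+\varepsilon(2\pi G^\mu(0,0))^{-n/2}\big)-\Xi(\mu).$$

If $H\le0$, then $G^\mu(0,0)\le C\log(1/\mu)$ and $\Xi(\mu)\le C\mu\log(1/\mu)$ for small $\mu$, so $\varepsilon_c=0$. If $0<nH<d$, we get $\mathrm F(\varepsilon)\ge c\varepsilon L^{-nH}-CL^{-d}$ for $\varepsilon\le1\le L$. Taking for $L$ a large multiple of $\varepsilon^{-1/(d-nH)}$ gives the required bound.

For $nH=d$ we need a branching construction. We state it abstractly, since it is used again in Section 7.

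**LEMMA 3.2.** *There is an absolute constant $K_0$ with the following property. Let $L=2^J$ and $0<a\le\frac12$. Let $\mathsf w$ be a positive function on the subsets of $B_{3L}$ such that $\mathsf w(\{x\})\ge aL^{-d}$ and*

$$\mathsf w(A\cup\{x\})\ge a\,2^{-jd}\,\vartheta(J-j)\,\mathsf w(A)$$

*whenever $x\notin A$, $0\le j<J$ and $2^j\le|x-y|<2^{j+1}$ for some $y\in A$. If $a\sum_{t=1}^J\vartheta(t)\ge K_0$, then $\sum_A\mathsf w(A)\ge e^{1/a}$.*

PROOF. Define $I$ by $2^{I-1}<1/a\le2^I$, and let $K:=K_0-6$. Starting from $J-1$ and going down, choose integer intervals $\mathcal J_0,\dots,\mathcal J_{I-1}\subset[0,J-1]$, with two unused integers between consecutive ones, such that

$$a\sum_{j\in\mathcal J_i}\vartheta(J-j)\ge K2^{i-I}.$$

This is possible because $\vartheta\le1$ and $K+3Ia\le K_0$. Let $r_i:=2^{\min\mathcal J_i}$ and $R_i:=2^{1+\max\mathcal J_i}$, so that $R_{i+1}=r_i/4$.

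Let $A_0$ be a singleton in $B_L$. Obtain $A_{i+1}$ from $A_i$ by giving each point one child, at a distance in $[r_i,R_i)$. All these sets lie in $B_{3L}$. By induction, $A_{i+1}$ is $r_i$-separated, and its pairs at distance less than $R_i$ are exactly the new parent–child pairs. Hence a given $A_{i+1}$ arises from the previous step in at most $2^{2^i}$ ways.

Let $Y_i$ be the total weight of the distinct sets obtained after $i$ steps. The shell $\{2^j\le|x|<2^{j+1}\}$ has at least $2^{jd}$ points. Therefore $Y_0\ge a$ and $Y_{i+1}\ge Y_i\,(K2^{i-I-1})^{2^i}$, which gives

$$\log Y_I\ge\log a+(2^I-1)\log(K/2)-2^{I+1}\log2 .$$

The right-hand side is at least $2^I$ if $K$ is large. $\square$

Let $nH=d$, $L=2^J$ and $\mu=L^{-2s}$. The conditional variance of $\phi_x$ given $\phi|_A$ is at most $\operatorname{Var}(\phi_x-\phi_y)$ for any $y\in A$. So, by Lemma 2.3(b) and (d), the weights $\mathsf w(A)=\varepsilon^{|A|}w^\mu(A)$ satisfy the two lower bounds of Lemma 3.2 with $a=c\varepsilon$. If $\varepsilon T_J\ge C$, Lemma 2.2 then gives $1/(c\varepsilon)\le CL^d\,\mathrm F(\varepsilon)+C$. Hence $\mathrm F(\varepsilon)\ge2^{-Jd}$ for small $\varepsilon$. Theorem 1.1 is proved.

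### 3.3. *Proof of Theorem 1.2.*

Let $\rho$ be an even log-concave density on $\mathbb R^k$ with covariance $\Sigma$. Then

$$(2\pi e)^{-k/2}\le\rho(0)\sqrt{\det\Sigma}\le C_0^k,\tag{3.2}$$

with $C_0$ absolute. The lower bound holds because $\rho(0)=\max\rho$ and Gaussian laws maximize entropy. The upper bound is the slicing theorem of Klartag and Lehec [16], in the equivalent form for even log-concave functions due to Ball [1].

For $U\subset B_N$, let $W^V(U)$ be the partition function without reward for fields that vanish off $U$. The Laplacian maps these fields bijectively onto a subspace $E_U\subset(\mathbb R^n)^{B_{N+1}}$, with Jacobian $\det(Q_U)^{n/2}$. Thus

$$W^V(U)=\det(Q_U)^{-n/2}\int_{E_U}\prod_xe^{-V(\eta_x)}\,d\eta .$$

The integral is the value at $0$ of the marginal of $\prod_xe^{-V(\eta_x)}$ on $E_U^\perp$, a space of dimension $k=n|B_{N+1}\setminus U|$. This marginal is even and log-concave, and its covariance lies between two positive multiples of the identity that depend only on $V$. By (3.2), $C^{-k}\le W^V(U)/W(U)\le C^k$, with $C=C(V)$. For $U=B_N\setminus A$ we have $k=n|A|+O(N^{d-1})$. Multiplying by $\varepsilon^{|A|}$ and summing over $A$ proves the theorem.

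## 4. Proof of Theorem 1.3.

In this section $nH>d$ and $\varepsilon>0$. We often omit the subscript $\varepsilon$.

### 4.1. *Two renormalization inequalities.*

For integers $r\ge1$, recall $h(r)$ from (2.5) and set

$$p(r):=\mathbb P_{B_{4r}}(\tau\cap B_r\ne\varnothing),\qquad u(r):=\sum_{\varnothing\ne A\subset B_r}\varepsilon^{|A|}w_{B_{4r}}(A).$$

By (M), $h$ is nonincreasing, and

$$\frac{u(r)}{1+u(r)}=\mathbb P_{B_{4r}}(\tau\neq\varnothing\mid\tau\subset B_r)\le p(r),\qquad p(R)\le C(R/r)^dp(r)\quad(R\ge r).\tag{4.1}$$

For the last bound, cover $B_R$ by translates of $B_r$ contained in $B_R$.

**LEMMA 4.1.** *The following bounds hold with $C$ independent of $\varepsilon$.*

(a) *For integers $K\ge40$, we have $p(Kr)\le CK^{d-nH}u(10r)+CK^{2d}p(r)^2$.*

(b) *If $p(2^i)\le1-\delta$ for all $0\le i\le l$, then $h(2^l)\le C\delta^{-1}2^{-lnH}\prod_{i=1}^l\big(1+C\delta^{-1}p(2^i)\big)$.*

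PROOF. Let $R\ge4r$ and $\Lambda\supset B_R$. For nonempty $A\subset B_r$,

$$\mathbb P_\Lambda(\tau\cap B_R=A)\le\varepsilon^{|A|}w_{B_R}(A)\le C(r/R)^{nH}\varepsilon^{|A|}w_{B_{4r}}(A).\tag{4.2}$$

The first inequality is (2.3). For the second, use the chain rule, with Lemma 2.3(a),(b) for one point of $A$ and monotonicity for the others.

(a) Work under $\mathbb P_{B_{4Kr}}$. If $\tau$ meets $B_{Kr}$, it meets $B_r(z)$ for some $z\in r\mathbb Z^d\cap B_{Kr}$. There are two cases. In the first, $\tau\cap B_{Kr}(z)\subset B_{10r}(z)$; by (4.2) this has probability at most $CK^{-nH}u(10r)$. In the second, $\tau$ also meets $B_r(z')$ for some $z'\in r\mathbb Z^d\cap B_{2Kr}$ with $|z-z'|>9r$. The boxes $B_{4r}(z)$ and $B_{4r}(z')$ are disjoint, so by (M) this has probability at most $p(r)^2$. Now sum over $z$ and $z'$.

(b) Let $\mathcal A_i$ be the family of sets $A\subset B_{2^i}$ that contain $0$ and, if $i\ge1$, are not contained in $B_{2^{i-1}}$. It is increasing. By (M), for $i\ge1$ and $\Lambda\supset B_{2^{i+2}}$,

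$$\mathbb P_\Lambda(\tau\cap B_{2^i}\in\mathcal A_i)\le p(2^i)h(2^{i-1}).\tag{4.3}$$

By (M) and (4.1), it follows that

$$\sum_{A\in\mathcal A_i}\varepsilon^{|A|}w_{B_{2^{i+2}}}(A)=(1+u(2^i))\,\mathbb P_{B_{2^{i+2}}}(\tau\in\mathcal A_i\mid\tau\subset B_{2^i})\le\delta^{-1}p(2^i)h(2^{i-1}).$$

For $i=0$ this sum is at most $\delta^{-1}$. Let $l\ge5$. Under $\mathbb P_{B_{2^l}}$, the event $0\in\tau$ means that $\tau\cap B_{2^{l-2}}\in\mathcal A_i$ for some $i\le l-2$. We use (4.2) for $i\le l-4$, and (4.3) for the two other values of $i$. With $a_l:=2^{lnH}h(2^l)$, we obtain

$$a_l\le C\delta^{-1}\Big(1+\sum_{i=1}^lp(2^i)a_{i-1}\Big).$$

This bound is trivial for $l\le4$. The discrete Gronwall inequality completes the proof. $\square$

### 4.2. *The delocalized regime.*

Fix $\varepsilon<\varepsilon_c$ and let $\alpha:=\frac12\log(\varepsilon_c/\varepsilon)$. In this subsection constants may depend on $\varepsilon$. The next lemma, proved in Appendix A.2, trades a boundary for a mass, at an arbitrarily small cost per contact.

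**LEMMA 4.2.** *For every $\eta>0$ there is $C_\eta$ such that, for all reals $1\le b\le t$ and all $A\subset B_t$,*

$$w_{B_{t+b}}(A)\le e^{\eta|A|}w^\mu(A),\qquad\mu:=C_\eta(t/b)^{2d(1+s)}b^{-2s}.$$

Take $\eta=\alpha$ and apply Lemma 2.2 at $\varepsilon_c$, where $\mathrm F$ vanishes. For some $q=q(d,s)>d$ we obtain

$$\sum_{A\subset B_t}(e^\alpha\varepsilon)^{|A|}w_{B_{t+b}}(A)\le\exp\big(C(t/b)^q\big).\tag{4.4}$$

We also need the cost of inserting one contact. Suppose that $|B_{t+b}\setminus U|\le K$. For $x\in B_t\cap U$ we have $\operatorname{dist}(x,U^c)^{-nH}\le b^{-nH}+\sum_{y\in B_{t+b}\setminus U}|x-y|^{-nH}$. Since $nH>d$, Lemma 2.3(a) yields

$$\sum_{x\in B_t\cap U}w_U(\{x\})\le C(K+t^db^{-nH}).\tag{4.5}$$

Write $k(t):=|\tau\cap B_t|$. We show that many contacts in a box force proportionally many in a thin shell around it, and that this cannot go on across a sequence of shrinking shells. The idea is borrowed from Widman's hole-filling technique [20], which was applied to Green functions of the pinned membrane in [3, 19].

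**PROPOSITION 4.3.** *For all $r\ge1$ and $K\ge0$, we have $\mathbb P_{B_{2r}}(k(r)\ge K)\le Ce^{-cK}$.*

PROOF. *Step 1.* We find $\delta\in(0,1)$ and $M\ge3^d$ such that, if $t\ge r$, $b\ge1$, $t+2b\le2r$ and $K\ge M(t/b)^q$, then

$$\mathbb P_{B_{2r}}\big(k(t+2b)=K,\ k(t)\ge(1-\delta)K\big)\le e^{-\alpha K/2}.\tag{4.6}$$

Condition on $\tau\setminus B_{t+b}=A_0$. Split the other contacts into $A_1\subset B_t$ and $A_2\subset B_{t+b}\setminus B_t$. By (2.2) and (2.3), the conditional probability of $(A_1,A_2)$ is at most

$$\varepsilon^{|A_1|}w_{B_{t+b}}(A_1)\cdot\varepsilon^{|A_2|}w_{B_{2r}\setminus(A_0\cup A_1)}(A_2).$$

On the event in (4.6), $|A_2|\le\delta K$. Insert the points of $A_2$ one at a time. At each stage at most $K$ sites of $B_{t+2b}$ are pinned, so (4.5) applies with $t+b$ in place of $t$, and its right-hand side is at most $CK$. The sum of the second factor over $A_2$ is therefore at most

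$$\sum_{j\le\delta K}\frac{(CK)^j}{j!}\le\delta^{-\delta K}e^{C\delta K}.$$

By (4.4), the sum of the first factor over $|A_1|\ge(1-\delta)K$ is at most $e^{-\alpha(1-\delta)K+CK/M}$. So (4.6) holds for small $\delta$ and large $M$.

*Step 2.* Let $\rho:=(1-\delta)^{1/q}$, and set

$$t_i:=2r-r\rho^i,\qquad b_i:=\tfrac12(t_{i+1}-t_i),\qquad K_i:=K(1-\delta)^{-i}.$$

We may assume that $K\ge M(4/(1-\rho))^q$. Then $K_i\ge M(2r/b_i)^q$ for all $i\ge0$.

Suppose that $k(t_0)\ge K_0$. Since $k\le|B_{2r}|$, there is a first $i$ with $k(t_{i+1})<K_{i+1}$. For this $i$,

$$k(t_{i+1})\ge k(t_i)\ge K_i>(1-\delta)k(t_{i+1}).$$

Moreover $M(2r/b_i)^q\le K_i\le|B_{2r}|$, which forces $b_i\ge1$. So (4.6) applies with $t=t_i$ and $b=b_i$, and the probability is at most $\sum_{i\ge0}\sum_{K'\ge K_i}e^{-\alpha K'/2}\le Ce^{-cK}$. $\square$

We can now prove part 1 of Theorem 1.3. Work under $\mathbb P_{B_{4r}}$ with $r$ large, and let $K:=\lceil c_1\log r\rceil$ and $b:=r/K$. Suppose that $1\le k(r)\le k(2r)<K$. Then one of the $K$ shells $B_{t+b}\setminus B_t$, with $t=r+ib$ and $0\le i<K$, contains no contact. Let $a:=(2r)^db^{-nH}\le1$. By (2.3) and (4.5), for a given $t$ this event has probability at most

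$$\sum_{A\subset B_t,\ 1\le|A|<K}\varepsilon^{|A|}w_{B_{t+b}}(A)\le\sum_{k=1}^K\frac{C^k}{k!}\,a(a+1)\cdots(a+k-1)\le a\,C^K .$$

With Proposition 4.3, we get $p(r)\le Ce^{-cK}+C^Kr^{d-nH}$. If $c_1$ is small, this gives $p(r)\le Cr^{-c}$.

Thus $\sum_ip(2^i)<\infty$, and $\sup_ip(2^i)<1$ because each term is less than one. Lemma 4.1(b) now gives $h(r)\le Cr^{-nH}$, and part 1 follows from (M).

### 4.3. *The critical and localized regimes.*

By (4.1), $u(10r)\le Cp(r)$ whenever $p(r)$ is below a small constant. Fix a large $K$ in Lemma 4.1(a). We find $c_0>0$, independent of $\varepsilon$ and $r$, such that $p(r)<c_0$ implies $p(Kr)\le p(r)/2$.

Suppose that $p_{\varepsilon_c}(r)<c_0$ for some $r$. By continuity, the same holds for some $\varepsilon>\varepsilon_c$. Then $h_\varepsilon(4K^jr)\le p_\varepsilon(K^jr)\to0$, and (2.5) gives $\mathrm F(\varepsilon)=0$, a contradiction. Hence $p_{\varepsilon_c}(r)\ge c_0$ for all $r$. Part 2 follows from (M), with $r=\lceil N/4\rceil$.

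For part 3, by (2.2) and (2.3),

$$\frac1{\mathbb P_{\varepsilon,N}(\tau\cap B=\varnothing)}\ge\sum_{A\subset B}\varepsilon^{|A|}\frac{W(B_N\setminus A)}{W(B_N)}\ge\mathcal Z_{\varepsilon,B}\,\frac{W(B_N\setminus B)}{W(B_N)}.$$

By Lemma 2.1, the right-hand side equals $\exp(\mathrm F(\varepsilon)|B|+o(N^d))$. Theorem 1.3 is proved.

## 5. Proof of Theorem 1.4.

Given $\tau$, the field is Gaussian, with covariance at most $G_{B_N}$. By Lemma 2.3(b) and (d),

$$N^{-2H}\,\mathbb E\big[|\varphi_x-\varphi_y|^2\mid\tau\big]\le C(|x-y|/N)^{H\wedge1},\qquad x,y\in B_N,\tag{5.1}$$

and $N^{-2H}\mathbb E[|\varphi_x|^2\mid\tau]\le C$. Tightness follows from Kolmogorov's criterion.

To identify the limits, we pass to the limit in (2.1). Let $f_N\in\mathbb R^{B_N}$, with $Q(f_N)$ bounded. Define $g_N$ on $\mathbb R^d$ by $\hat g_N(\xi):=N^{-d-H}\hat f_N(\xi/N)\mathbf 1_{[-\pi N,\pi N]^d}(\xi)$. Then $g_N(x/N)=N^{-H}f_N(x)$ and

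$$Q(f_N)=(2\pi)^{-d}\int\big(N\omega(\xi/N)\big)^{2s}|\hat g_N(\xi)|^2\,d\xi .$$

By Lemma 2.3(b), the sequence $g_N$ is bounded in $W^{s,2}(\mathbb R^d)$. Since $s>d/2$, every subsequence has a further subsequence that converges weakly and locally uniformly. The limit $g$ belongs to $\mathcal H$, and $\|g\|_{\mathcal H}^2\le\liminf Q(f_N)$ along that subsequence.

Conversely, $C_c^\infty((-1,1)^d)$ is dense in $\mathcal H$, by dilation and mollification. For $g$ in this class, $Q(N^Hg(\cdot/N))\to\|g\|^2_{\mathcal H}$ by dominated convergence; see (A.1).

Fix finitely many reals $a_i$ and points $v_i\in[-1,1]^d$, and let $\zeta_N:=N^{-H}\sum_ia_i\delta_{\lfloor Nv_i\rfloor}$. For sets $A_N\subset B_N$, put $\sigma_N^2:=\langle\zeta_N,G_{B_N\setminus A_N}\zeta_N\rangle$. The maximizer in (2.1) has energy $\sigma_N^2\le C$. The two preceding paragraphs therefore give the following.

- If $A_N/N$ eventually avoids each compact subset of $(-1,1)^d$, then
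$$\sigma_N^2\to\sup_{g\in\mathcal H}\Big\{2\sum_ia_ig(v_i)-\|g\|_{\mathcal H}^2\Big\}=\operatorname{Var}\Big(\sum_ia_i\Phi^1(v_i)\Big).$$
- If $A_N/N$ becomes dense in $[-1,1]^d$, every limit $g$ of maximizers vanishes, so $\sigma_N^2\to0$.

By Theorem 1.3, the set $\tau$ has the first property in probability if $\varepsilon<\varepsilon_c$, and the second if $\varepsilon>\varepsilon_c$. The finite-dimensional distributions thus converge as claimed.

Finally, let $\varepsilon=\varepsilon_c$. With probability at least $c_0$ there is a point $x\in\tau\cap B_{N/2}$. If $\delta$ is small, (5.1) and Lemma 2.3(a) then give $G_{B_N\setminus\tau}(y,y)\le G_{B_N}(y,y)-cN^{2H}$ for $|y-x|\le\delta N$. So $N^{-d}\sum_y\mathbb E|\widehat\varphi_N(y/N)|^2$ stays below its value for $\varepsilon=0$ by a fixed amount. Fourth moments are bounded, so every limit point $\Psi$ satisfies $\mathbb E\int|\Psi|^2<\mathbb E\int|\Phi|^2$. The proof is complete.

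## 6. Proof of Theorem 1.5.

In this section $d\ge2$, $s>d/2$ is an integer, and $\kappa:=ns\ge nH$ is large. **Constants depend only on $d$.** We use a Peierls argument in which $\kappa$ is the inverse temperature. Pinned islands interact at long range through the bubble around them, so we need an energy bound that also controls their positions.

### 6.1. *An energy bound.*

For finite $U$ and $x\notin U$, let $\rho_x$ be the distance from $x$ to $\{y\notin U:y\prec x\}$. If $\rho_x>1$, then $x$ has a neighbor in $U$. So there are at most $|\partial U|$ such sites.

**LEMMA 6.1.** *Define $\mathcal E(U):=\lambda(0)|U|-\log W(U)$. Then*

$$\mathcal E(U)\ge c\kappa\Big(|\partial U|+\sum_{x\notin U}\log\rho_x\Big).$$

PROOF. We have Szegő's formula $|B_N|^{-1}\log\det Q_{B_N}\to\int\log\omega^{2s}d\theta$. Indeed, the lower bound is (2.4), and the upper bound follows from the convergence of the moments of the spectral distribution of $Q_{B_N}$. Hence

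$$\mathcal E(U)=\frac n2\Big(\log\det Q_U-|U|\int\log\omega^{2s}d\theta\Big).$$

By Andréief's identity, $\det Q_U=\int\prod_{i=1}^{|U|}\omega(\theta_i)^{2s}\,d\nu_U$, where $\nu_U$ is the probability with density $|\det(e^{i\theta_j\cdot x})_{j\le|U|,\,x\in U}|^2/|U|!$. This measure does not depend on $s$. By Jensen's inequality, $\mathcal E(U)/(ns)$ is nondecreasing in $s$, and it does not depend on $n$. We may therefore assume that $n=1$ and $s=\lfloor d/2\rfloor+1$.

For small $c$, the function $-\log t-ct^2$ is convex on $(0,\|Q\|]$. Applying (2.4) to it gives

$$2\mathcal E(U)\ge c\Big(|U|\int\omega^{4s}d\theta-\operatorname{tr}Q_U^2\Big)=c\sum_{x\in U,\,y\notin U}Q(x,y)^2\ge c|\partial U|.\tag{6.1}$$

In the last step, $Q(x,y)$ is a nonzero integer for neighbors $x,y$, because all the terms in the matrix power $(-\Delta)^s(x,y)$ have the same sign.

Next take a cube $\Lambda\supset U$ so large that $\operatorname{dist}(x,\Lambda^c)\ge\rho_x$ whenever $\rho_x>1$. Removing the sites of $\Lambda$ in increasing order gives $W(\Lambda)=\prod_{x\in\Lambda}z_x$, where

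$$z_x:=\big(2\pi G_{\{y\in\Lambda:\,y\succeq x\}}(x,x)\big)^{1/2}\le e^{\lambda(0)}$$

by Lemma 2.1. Now remove only the sites of $\Lambda\setminus U$, again in increasing order. Removing $x$ divides $W$ by at least $\max(z_x,c\rho_x^H)$, by monotonicity and Lemma 2.3(a). Therefore

$$\mathcal E(U)\ge\sum_{x\notin U}(H\log\rho_x-C)^+\ge H\sum_{x\notin U}\log\rho_x-C|\partial U|.$$

A suitable convex combination of this bound and (6.1) proves the lemma. $\square$

### 6.2. *Counting contours.*

**LEMMA 6.2.** *Let $\mathcal U_\ell$ be the family of sets $U\subset B_N$ whose linked components all have diameter at least $\ell$. If $\kappa$ is large, then*

$$\sum_{U\in\mathcal U_\ell}e^{|\partial U|-\mathcal E(U)}\le\exp\big(|B_N|e^{-cn(s+\ell)}\big).$$

PROOF. Call two edges adjacent if they have endpoints at $\ell^1$ distance at most $s$. The components of $\partial U$ for this relation are the *contours* of $U$, and they determine $U$. A contour $\Gamma$ contains an even number of sides of every unit square. Since $d\ge2$, it follows that $\Gamma=\partial V_\Gamma$ for a unique finite set $V_\Gamma$. Let $x_\Gamma$ be the first point of $V_\Gamma$. It is an endpoint of an edge of $\Gamma$, so different contours have different first points.

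Let $\mathcal N_\Gamma$ be the set of sites within $\ell^1$ distance $s$ of an endpoint of $\Gamma$. It is connected, and every edge of $\partial U$ that touches it belongs to $\Gamma$. So, on $\mathcal N_\Gamma$, the set $V_\Gamma$ coincides either with $U$ or with $U^c$. We call $\Gamma$ *free* in the first case and *pinned* in the second.

Suppose that $\Gamma$ is free. Then $x_\Gamma\in U$, and its linked component is contained in $V_\Gamma$. Indeed, a link leaving $V_\Gamma$ ends in $\mathcal N_\Gamma\setminus V_\Gamma\subset U^c$. Hence $\ell\le\operatorname{diam}V_\Gamma\le(s+1)|\Gamma|$, and so

$$\kappa|\Gamma|\ge n(s+\ell)/3 .\tag{6.2}$$

Suppose that $\Gamma$ is pinned, and let $x:=x_\Gamma\notin U$. Take $y\notin U$ with $y\prec x$ and $|y-x|=\rho_x$. Join $x$ to $y$ by a shortest lattice path that starts in the first coordinate in which they differ. All the vertices of this path except $x$ precede $x$. Its second vertex lies in $\mathcal N_\Gamma\setminus V_\Gamma\subset U$. So a later edge of the path belongs to some contour $\Gamma'$, which satisfies

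$$x_{\Gamma'}\prec x_\Gamma,\qquad\operatorname{dist}(x_\Gamma,\Gamma')\le\rho_{x_\Gamma}.$$

We call $\Gamma'$ the parent of $\Gamma$. The contours now form a forest whose roots are the free contours. By Lemma 6.1, for some $b\ge c\kappa$,

$$e^{|\partial U|-\mathcal E(U)}\le\prod_\Gamma e^{-b|\Gamma|}\prod_{\Gamma\text{ pinned}}\big(1\vee\operatorname{dist}(x_\Gamma,\Gamma')\big)^{-b}.$$

There are at most $(Cs^d)^k$ contours with $k$ edges and a given first point. Since $s\le\kappa$, we have $Cs^de^{1-b}\le e^{-b/2}$ for large $\kappa$.

We claim that the total weight of the possible families of descendants of a contour $\Gamma$ is at most $e^{|\Gamma|}$. By induction on the depth, this weight is at most

$$\exp\Big(\sum_{x\in\mathbb Z^d}\big(1\vee\operatorname{dist}(x,\Gamma)\big)^{-b}\sum_{k\ge1}e^{-bk/2}\Big)\le\exp\big(C|\Gamma|e^{-b/2}\big)\le e^{|\Gamma|},$$

as claimed. Summing over the sets of roots gives the bound $\exp(|B_N|\sum_ke^{-bk/2})$, where $k$ ranges over the sizes allowed by (6.2). $\square$

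### 6.3. *Conclusion.*

Let $\varepsilon>\varepsilon_c$, and let $U_\ell$ be the union of the bubbles of diameter at least $\ell$. The function $W$ factorizes over bubbles. So, by Lemma 2.1, for $U\in\mathcal U_\ell$,

$$\mathbb P_{\varepsilon,N}(U_\ell=U)\le\frac{W(U)\,\mathcal Z_{\varepsilon,B_N\setminus U}}{\mathcal Z_{\varepsilon,N}}\le\exp\big(-\mathcal E(U)-\mathrm F(\varepsilon)|U|+o(N^d)\big).$$

The error comes only from the denominator, so it is uniform in $U$. Lemma 6.2 and Jensen's inequality yield

$$\limsup_{N\to\infty}\frac1{|B_N|}\,\mathbb E_{\varepsilon,N}\big[\,|\partial U_\ell|+\mathrm F(\varepsilon)|U_\ell|\,\big]\le e^{-cn(s+\ell)}.\tag{6.3}$$

A bubble of diameter $k$ has at most $(k+1)^d$ sites and contributes at least one edge to $\partial U_k$. Hence, for every $L>\ell$,

$$|U_\ell|\le\sum_{k=\ell}^{L-1}(k+1)^d|\partial U_k|+|U_L|.$$

Take expectations, divide by $|B_N|$, and let $N\to\infty$ and then $L\to\infty$. By (6.3), the last term disappears because $\mathrm F(\varepsilon)>0$. For large $\kappa$ and a smaller $c$, we obtain

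$$\limsup_{N\to\infty}|B_N|^{-1}\,\mathbb E_{\varepsilon,N}|U_\ell|\le e^{-cn(s+\ell)} .$$

This bound no longer involves $\mathrm F(\varepsilon)$.

The event $x\in U_\ell$ is increasing in the set of unpinned sites. By (M), $\mathbb P_{\varepsilon,\Lambda}(x\in U_\ell)\le\mathbb P_{\varepsilon,N}(x+z\in U_\ell)$ whenever $\Lambda+z\subset B_N$. Averaging over $z$ proves (1.2) for $\varepsilon>\varepsilon_c$. It extends to $\varepsilon_c$, which is positive, by continuity in finite volume.

Taking $\ell=0$ gives $\mathbb E_{\varepsilon,N}|\tau|\ge(1-e^{-cns})|B_N|$, and hence the bound on $\mathrm F$. With probability tending to one, all bubbles have diameter $O(\log N)$. On this event the conditional variances given $\tau$ are $O((\log N)^{2H})$, by Lemma 2.3(b). A union bound gives the estimate on the maximum, and Theorem 1.5 is proved.

## 7. Proof of Theorem 1.6.

Fix $n>d$ and let $\beta=nH-d>0$ be small. Then $H$ stays in a compact subset of $(0,1)$. The constants in the bound on $\Xi$, in Lemmas 2.3 and 4.1, and in the next lemma are uniform on such a set. So **in this section constants depend only on $d$ and $n$.**

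At the critical point we cannot afford the cost per contact in Lemma 4.2. The following comparison, proved in Appendix A.3, has no such cost.

**LEMMA 7.1.** *Let $0<H<1$, $r\ge1$ and $0<\mu\le r^{-2s}$, and let $\phi$ be a Gaussian field with covariance $G^\mu$. If $x\in A\subset B_r$ and $A'$ is a finite set disjoint from $A$, then*

$$\frac{w^\mu(A\cup A')}{w^\mu(A')}\ge c\,\Big(\frac{r^{2H}}{\operatorname{Var}(\phi_x\mid\phi|_{A'})}\Big)^{n/2}w_{B_{4r}}(A).$$

### 7.1. *The critical coupling is small at all scales.*

We claim that

$$u_{\varepsilon_c}(r)\le C_1\beta\qquad\text{for all integers }r\ge1.\tag{7.1}$$

Let $J:=\lceil1/\beta\rceil$, $L:=2^J$ and $\mu:=(rL)^{-2s}$. For $Z\subset B_{3L}$, let $\mathsf w(Z)$ be the sum of $\varepsilon_c^{|A|}w^\mu(A)$ over the sets $A\subset\bigcup_{z\in Z}B_r(3rz)$ that meet each of these disjoint boxes. Lemmas 7.1 and 2.3 give

$$\mathsf w(\{z\})\ge c\,u_{\varepsilon_c}(r)L^{-nH},\qquad\mathsf w(Z\cup\{z\})\ge c\,u_{\varepsilon_c}(r)|z-y|^{-nH}\,\mathsf w(Z)\quad(y\in Z,\ z\notin Z).$$

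Here $\vartheta\equiv1$ and $L^\beta\le4$. So the two lower bounds of Lemma 3.2 hold for any $a\le c'u_{\varepsilon_c}(r)$.

On the other hand, Lemma 2.2 in $B_{10rL}$ gives $\sum_Z\mathsf w(Z)\le C$, because $\mathrm F(\varepsilon_c)=0$. If $c'u_{\varepsilon_c}(r)\ge K_0/J$, Lemma 3.2 with $a=K_0/J$ would give $e^{J/K_0}\le C$. This is false for small $\beta$, and (7.1) follows.

### 7.2. *Conclusion.*

Let $\varepsilon\ge\varepsilon_c$ and $r\ge2$, and suppose that $u_\varepsilon(r')\le2C_1\beta$ for all $r'<r$. Then $p_\varepsilon(1)\le C\varepsilon\le Cu_\varepsilon(1)\le C\beta$. For small $\beta$, Lemma 4.1(a) with $K=40$ gives by induction $p_\varepsilon(40^j)\le C_2\beta$ as long as $40^j\le r$. By (4.1), $p_\varepsilon(r')\le C\beta$ for all $r'\le r$. Lemma 4.1(b), with $\delta=\frac12$, then yields

$$h_\varepsilon(r)\le Cr^{-d+C\beta}.\tag{7.2}$$

By (7.1), this applies to every $r$ when $\varepsilon=\varepsilon_c$. The first statement of the theorem follows.

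Now let $\varepsilon>\varepsilon_c$ be so close to $\varepsilon_c$ that $u_\varepsilon(1)\le2C_1\beta$. By (2.5), the bound (7.2) cannot hold for all $r$. So there is a first $r\ge2$ with $u_\varepsilon(r)>2C_1\beta$, and (7.2) holds for this $r$.

The derivative of $\log(1+u(r))$ with respect to $\log\varepsilon$ is $\mathbb E_{B_{4r}}[\,|\tau|\mid\tau\subset B_r]$. By (M), it is at most $|B_r|h_\varepsilon(r)\le Cr^{C\beta}$ throughout $[\varepsilon_c,\varepsilon]$. Therefore

$$c\beta\le\log\frac{1+u_\varepsilon(r)}{1+u_{\varepsilon_c}(r)}\le Cr^{C\beta}\log(\varepsilon/\varepsilon_c),$$

so that $1/r=O((\varepsilon-\varepsilon_c)^{1/(C\beta)})$. Finally, (2.5) and (7.2) give $\mathrm F(\varepsilon)=O(r^{-d/2})$. Theorem 1.6 is proved.

## APPENDIX: SOME FOURIER ESTIMATES

Let $1\le b\le t$. Suppose that $\chi$ is supported in $B_{4t}$ and that its finite differences of order $k$ are bounded by $C_kb^{-k}$, for all $k\ge0$. Since $\omega^{2k}|\hat\chi|\le\|\Delta^k\chi\|_1$, we have, for every $M$,

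$$|\hat\chi(\theta)|\le C_M\,t^d(1+b|\theta|)^{-M}.\tag{A.1}$$

If $t=b=r$, we call $\chi$ a *bump at scale $r$*. For such a bump and every $a\ge0$,

$$\|\omega^a\hat\chi\|_2\le C_a\,r^{d/2-a}.\tag{A.2}$$

### A.1. Proof of Lemma 2.3.

(a) Let $r:=\operatorname{dist}(x,U^c)$. Test $G_U(x,x)$ with a bump at scale $r$, centered at $x$, equal to one at $x$ and supported in $U$. By (A.2), its energy is at most $Cr^{-2H}$.

(b) If $f\in\mathbb R^{B_L}$, then $|\hat f|^2\le|B_L|\,\|f\|_2^2$. So the frequencies $|\theta|\le c/L$ carry at most half of $\|f\|_2^2$, and $Q(f)\ge c\mu\|f\|_2^2$. By (2.1), this gives $G_{B_L}\le CG^\mu$. The bound on $G^\mu(0,0)=\int(\omega^{2s}+\mu)^{-1}d\theta$ follows by scaling, since $2s>d$.

(c) We may assume that $y=0$ and $x_1=|x|$. Let $\psi\in C_c^\infty((-1,1)^d)$ satisfy $\psi(v)=v_1$ on $[-\frac12,\frac12]^d$. For $j+2\le i\le j+t$, set $f_i:=2^{iH}\psi(\cdot/2^i)$. Then $f_i\in\mathbb R^U$ and $f_i(x)\ge2^{j+i(H-1)}$. By (A.2), for $i\le i'$,

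$$|\langle f_i,Qf_{i'}\rangle|\le\|\hat f_i\|_2\,\|\omega^{2s}\hat f_{i'}\|_2\le C2^{-s(i'-i)}.$$

If $H<1$, test with $f_{j+2}$. If $H>1$, test with $f_{j+t}$. If $H=1$, test with $\sum_if_i$, which has energy at most $Ct$ and value at least $(t-1)2^j$ at $x$.

(d) The variance is at most $C\int\min(1,|\theta|^2|x-y|^2)\,(|\theta|^{2s}+L^{-2s})^{-1}d\theta$. Split the integral at $|\theta|=1/L$ and at $|\theta|=1/|x-y|$. $\square$

### A.2. Proof of Lemma 4.2.

Take $\chi$ as in (A.1), with $\mathbf 1_{B_t}\le\chi\le\mathbf 1_{B_{t+b}}$. Then $\|\hat\chi\|_1\le C(t/b)^d$ and $\|\omega^s\hat\chi\|_1\le C(t/b)^db^{-s}$.

The triangle inequality gives $|\omega(\theta)-\omega(\theta')|\le\omega(\theta-\theta')$. Let $\delta\in(0,1)$. Distinguishing whether or not $\omega(\theta-\theta')\le\delta\,\omega(\theta')$, we get

$$|\omega(\theta)^s-\omega(\theta')^s|\le C\delta\,\omega(\theta')^s+C\delta^{-s}\omega(\theta-\theta')^s .$$

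By Young's convolution inequality, for every $f\in\ell^2(\mathbb Z^d)$,

$$\|Q^{1/2}(\chi f)-\chi Q^{1/2}f\|_2\le C(t/b)^d\big(\delta\|Q^{1/2}f\|_2+\delta^{-s}b^{-s}\|f\|_2\big).$$

Choose $\delta=c_\eta(b/t)^d$ with $c_\eta$ small. Then $Q(\chi f)\le e^{2\eta/n}(Q(f)+\mu\|f\|_2^2)$, with $\mu$ as in the statement.

If $\zeta$ is supported in $B_t$, then $\langle\zeta,\chi f\rangle=\langle\zeta,f\rangle$. Using $\chi f$ in (2.1) gives $G_{B_{t+b}}\ge e^{-2\eta/n}G^\mu$ as quadratic forms on $\mathbb R^{B_t}$. The lemma follows by taking determinants. $\square$

### A.3. Proof of Lemma 7.1.

Let $m:=r^{-2s}$. Choose bumps $\chi_1,\chi_2$ at scale $r$ such that $\mathbf 1_{B_r}\le\chi_1\le\mathbf 1_{B_{2r}}$ and $\mathbf 1_{B_{3r}}\le\chi_2\le\mathbf 1_{B_{4r}}$.

*Step 1: removing the boundary.* For $\zeta\in\mathbb R^{B_r}$, use $f=\chi_2G^m\zeta$ in (2.1), and bound $Q$ by $Q+m$. Completing the square gives

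$$G^m\le G_{B_{4r}}+S_1\ \text{ on }\mathbb R^{B_r},\qquad S_1:=\mathsf k\,(Q+m)\,\mathsf k^*,\qquad\mathsf k:=\chi_1G^m(1-\chi_2).$$

The derivatives of order $a$ of the symbol $m/(\omega^{2s}+m)$ are bounded by $C_a|\theta|^{-a}$. Decompose this symbol smoothly into dyadic pieces $|\theta|\asymp2^{-i}$. After integration by parts, the $i$th piece contributes at most $C_{a,M}2^{-i(d+a)}(1+2^{-i}|z|)^{-M}$ to any difference of order $a$ of $z\mapsto mG^m(0,z)$. The sum over $i$ is at most $C_a(1+|z|)^{-d-a}$.

The kernel $\mathsf k(x,y)$ vanishes unless $x\in B_{2r}$ and $|x-y|\ge r$. So its mixed differences of total order $a$ have $\ell^2(\mathbb Z^{2d})$ norm at most $C_ar^{2s-a}$. Since $\omega^{2s}+m\le2m(1+(r\omega)^{2\lceil s\rceil})$, it follows that

$$\operatorname{tr}(QS_1)=\|Q^{1/2}\,\mathsf k\,(Q+m)^{1/2}\|_{\mathrm{HS}}^2\le Cm^2r^{4s}=C .$$

*Step 2: lowering the mass.* Write $\phi=\phi'+\psi$, where $\phi'$ has covariance $G^m$ and $\psi$ is an independent stationary Gaussian field. The spectral density of $\psi$ is at most $\min(\omega^{-2s},m\omega^{-4s})$. Let $X$ be an independent standard normal variable, and let $S_2$ be the covariance of $\chi_1\cdot(\psi-\psi_0+r^HX)$.

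Put $e_\theta(x):=e^{i\theta\cdot x}$. By (A.1), $Q(\chi_1(e_\theta-1))$ is at most $Cr^{d-2s}(r|\theta|)^2$ if $|\theta|\le1/r$, and at most $Cr^d|\theta|^{2s}$ otherwise. Since $d<2s<d+2$,

$$\operatorname{tr}(QS_2)\le C+Cr^{d-2s+2}\int_{|\theta|\le1/r}|\theta|^{2-2s}d\theta+Cr^dm\int_{|\theta|>1/r}|\theta|^{-2s}d\theta\le C .$$

*Step 3: determinants.* On $B_r$, the field $\tilde\phi:=\phi-\psi_0+r^HX$ has covariance $G^m+S_2\le G_{B_{4r}}+S$, where $S:=S_1+S_2$ is nonnegative and supported in $B_{4r}$. Write $\mathsf G:=G_{B_{4r}}|_{A\times A}$. By (2.1), $\langle f|_A,\mathsf G^{-1}f|_A\rangle\le Q(f)$ for all $f\in\mathbb R^{B_{4r}}$. Hence

$$\det\operatorname{Cov}(\tilde\phi|_A)\le\det\mathsf G\cdot\exp\operatorname{tr}(\mathsf G^{-1}S|_{A\times A})\le\det\mathsf G\cdot e^{\operatorname{tr}(QS)}\le C\det\mathsf G .$$

Let $\Sigma$ be the covariance matrix of the increments $(\phi_y-\phi_x)_{y\in A\setminus\{x\}}$. They are also the increments of $\tilde\phi$, and given them, $\tilde\phi_x$ has variance at least $r^{2H}$. Therefore $\det\Sigma\le Cr^{-2H}\det\mathsf G$. Conditioning decreases Gaussian covariances, so

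$$\det\operatorname{Cov}(\phi|_A\mid\phi|_{A'})\le\operatorname{Var}(\phi_x\mid\phi|_{A'})\,\det\Sigma\le Cr^{-2H}\operatorname{Var}(\phi_x\mid\phi|_{A'})\,\det\mathsf G .$$

Raising this inequality to the power $-n/2$ proves the lemma. $\square$
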